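\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Isom}{Isom}

\newcommand{\ra}{\rightarrow}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
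\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\fkA}{\mathfrak{A}}
\newcommand{\fkB}{\mathfrak{B}}
\newcommand{\fkU}{\mathfrak{U}}

\begin{document}
\title[A de Rham local system that is semistable on no alteration]{A de Rham local system on a quasi-compact rigid variety that is semistable on no alteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we construct a de Rham $\Z_p$-local system of rank three on a smooth, separated, quasi-compact rigid analytic variety over $\Q_p$ whose pullback to every alteration fails to be semistable at some classical point. Thus the finite \'etale form of the relative $p$-adic monodromy conjecture, due to Liu and Zhu, is false for quasi-compact varieties. Moreover, the local monodromy theorems of Shimizu and Du cannot be globalized even by ramified covers. The proof combines Drinfeld's lemma with the congruence subgroup property of $\SL_2(\Z[1/\ell])$.
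\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Throughout, $K$ stands for a complete discretely valued extension of $\Q_p$ whose residue field $k$ is perfect.

By Berger's $p$-adic monodromy theorem \cite{Berger}, a de Rham representation of the Galois group of $K$ is semistable over a finite extension. Now consider a de Rham $\Z_p$-local system $\bL$ on a smooth rigid analytic variety $X$ over $K$. We call $\bL$ \emph{pointwise semistable} if its stalk at each classical point is semistable. Shimizu \cite[Theorem 1.1]{Shimizu} proved that each $K$-rational point has an open neighborhood on which $\bL$ is pointwise semistable after a finite extension of $K$. With a finite \'etale cover of the neighborhood in place of the field extension, this is now known around every point of the adic space $X$. It was proved by Diao, Moon, and Yao for curves \cite[Theorem 5.1]{DMY} and by Du in general \cite[Theorem 1.4]{Du}.

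If $X$ is quasi-compact, finitely many such neighborhoods cover $X$, and one would like to replace the local covers by one finite cover of $X$. Liu and Zhu \cite[Remark 1.4]{Liu-Zhu} predicted that a finite \'etale cover suffices. This is also the global version of Shimizu's theorem asked for in \cite[Remark 1.4]{Shimizu}. We show that the prediction fails, and that allowing ramification does not help. By an \emph{alteration} we mean a proper surjective morphism that is finite over the complement of a nowhere dense Zariski closed subset.

\begin{thm}[cf.~Theorem~\ref{thm:main}]\label{thm:intro}
There exist a smooth, separated, quasi-compact, and geometrically connected rigid analytic variety $X$ over $\Q_p$ and a de Rham $\Z_p$-local system $\bL$ of rank three on $X$ with the following property: for every $K$ and every alteration $X'\ra X_K$, the pullback of $\bL$ to $X'$ is not pointwise semistable.

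In particular, $\bL$ is not pointwise semistable on any finite \'etale cover of $X$.
\end{thm}

\begin{rem}
A suitable finite \'etale cover exists for the Tate module of an abelian scheme (see \cite[Remark 1.4]{Shimizu}) and for local systems with a single Hodge--Tate weight \cite[Theorem 1.6]{Shimizu-HT}. Our $\bL$ has exactly two Hodge--Tate weights, and they differ by one. A suitable finite ramified cover exists when $X$ is a projective curve \cite[Theorem 1]{DMY} or a unit torus \cite[Remark 1.3]{Du}. In the negative direction, Lawrence and Li \cite{Lawrence-Li} showed that extensions of the base field alone are not enough.
\end{rem}

\begin{rem}
The variety that we construct is neither proper nor algebraic; in fact it contains no divisor. We do not settle the conjecture of Liu and Zhu for proper or for algebraic varieties. Nor do we treat Du's variant with coverings of infinite degree (see \cite[Remark 1.3]{Du}). We have not tried to minimize the dimension of $X$.
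\end{rem}

\medskip

Let us describe the proof. We start from an affinoid piece $S_0$ of the modular curve of level $\Gamma_1(p^2)$ and its universal elliptic curve $\calE$. Some fibers of $\calE$ have additive reduction, and this persists on every cover of $S_0$ whose geometric monodromy group is a $p$-group. The usual remedy is a level structure prime to $p$. We attach further pieces to $\calE$ so that a $p$-adic local system containing the Tate module extends over them, whereas only covers with $p$-group monodromy do.

Two kinds of pieces are used. The first is a mapping torus of the Hecke correspondence at a prime $\ell\neq p$. A cover that extends over it is invariant under the correspondence, and we have the following result.

\begin{thm}[cf.~Theorem~\ref{thm:Hecke}]
If a finite \'etale cover of $S_0$ is Hecke invariant and its geometric monodromy around the cusp $\infty$ has $p$-power order, then its geometric monodromy group is a $p$-group.
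\end{thm}

For algebraic covers, this follows from Ihara's amalgam and the congruence subgroup property of $\SL_2(\Z[1/\ell])$, by an argument of Serre (see his letter in \cite{Thompson}). What we add is that a Hecke invariant cover of the affinoid $S_0$ is algebraic.

The second kind of piece controls the cusp, and it is the main new ingredient.

\begin{thm}[cf.~Theorem~\ref{thm:loop}]\label{thm:loop intro}
There exist a smooth, separated, quasi-compact rigid analytic variety $B$ and a cycle $C\subset B$ of two projective lines such that
\begin{enumerate}
\item some $\Z_p$-torsor on a formal model of $B$ has monodromy $1$ around $C$;
\item every finite \'etale cover of $B$ has monodromy of $p$-power order around $C$.
\end{enumerate}
\end{thm}

The space $B$ is a tube around a mapping torus of a partial Frobenius on $\A^2_{\F_p}$. As in class field theory via shtukas of rank one, Drinfeld's lemma \cite{Drinfeld} forces the relevant covers of $\A^1$ to be abelian, and hence of $p$-power degree.

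To connect the two theorems, write the points of $\calE$ near the cusp as pairs $(x,y)$, where $x$ is the Tate parameter and $y\in\bG_m/x^{\Z}$. The $p$-power roots of $x$ and $y$ define a local system of rank three, which is preserved by $\gamma(x,y)=(xy,y)$. Near $y=1$, the powers of $\gamma$ interpolate to an action of $\Z_p$. We may therefore twist by the torsor of Theorem~\ref{thm:loop intro}, so that $\gamma$ becomes the monodromy around $C$. Then $\gamma$ acts with $p$-power order on every finite \'etale cover. This excludes prime-to-$p$ roots of $x$, as required. Finally, we build our mapping tori over an analytic torus without curves and arrange that $X$ has no divisor. By purity of the branch locus, this reduces alterations to finite \'etale covers.

\medskip

The article is organized as follows. Section~\ref{section:prelim} constructs mapping tori. Sections~\ref{section:loop} and \ref{section:Hecke}, which are independent of each other, prove the two auxiliary theorems. We define $X$ and $\bL$ in Section~\ref{section:construction} and prove Theorem~\ref{thm:intro} in Section~\ref{section:main}.

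\medskip
\noindent
\textbf{Notation.}
A \emph{variety} is a rigid analytic variety, regarded as an adic space, and $\bB^m$ is the closed unit polydisk. A \emph{divisor} is a Zariski closed subset of pure codimension one. A \emph{cover} is a finite \'etale morphism, and it is \emph{split} if it is a disjoint union of copies of the base. To \emph{enlarge $K$} is to replace it by a finite extension.

A connected variety with a rational point is geometrically connected \cite[\S 3.2]{Conrad}. Let $Y$ be a cover of a geometrically connected variety over $K$. After enlarging $K$, it is split over some rational point. From then on its monodromy group no longer changes with $K$, and we call this group the \emph{geometric monodromy group} of $Y$.

\section{Preliminaries on covers and mapping tori}\label{section:prelim}

In this section, we explain how to impose a prescribed invariance on all covers and all divisors of a variety by embedding it into a larger one.

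\subsection{Covers of proper families}

\begin{lem}\label{lem:proper}
Let $T$ be a smooth quasi-compact variety over $K$.
\begin{enumerate}
\item Pullback is an equivalence between covers of $T$ and covers of $T\times\bP^m$.
\item If $E\ra T$ is an elliptic curve and $Y$ is a cover of $E$, then $[n]^\ast Y$ comes from $T$ for some $n\geq1$.
\item Let $M$ be a smooth, proper, geometrically connected variety and $a,a'\in M(K)$. The restrictions of a cover $Y$ of $T\times M$ to $T\times a$ and to $T\times a'$ are isomorphic after enlarging $K$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow \cite[Expos\'e X, \S 1]{SGA1}. We may assume that $T$ is connected. Let $h\colon T'\ra T$ be smooth and proper with geometrically connected fibers, let $Y$ be a cover of $T'$, and let $Y\ra Y_0\ra T$ be the Stein factorization \cite[9.6.3]{BGR}. Take a classical point $t$, and enlarge $K$ for the moment so that $t$ is rational and the components of $Y_t$ are geometrically connected. By flatness, the functions on an infinitesimal neighborhood of such a component come from the base. The theorem on formal functions then shows that $Y_0\ra T$ is \'etale over $t$ with fiber $\pi_0(Y_t)$.

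Suppose that $Y$ is split over one geometric fiber of $h$ above a classical point. Then $Y\ra h^\ast Y_0$ is a map of covers of the connected variety $T'$ which is bijective on that fiber, so it is an isomorphism. Also, $h^\ast$ is fully faithful because $h_\ast\calO_{T'}=\calO_T$. Parts (1) and (2) now follow from GAGA and the description of the covers of projective spaces and elliptic curves.

For (3), enlarge $K$ so that $T$ has a rational point $t$ and $Y|_{t\times M}$ is split by a geometrically connected cover $M'\ra M$ with rational points above $a$ and $a'$ (we treat the components of $T$ separately). The pullback of $Y$ to $T\times M'$ comes from $T$, and the assertion follows.
\end{proof}

\subsection{Mapping tori}

\begin{lem}\label{lem:gluing}
Let $B'$ and $B''$ be quasi-compact open subsets of a separated variety $B$. Let $A'\ra B'$ and $A''\ra B''$ be morphisms from smooth, separated, quasi-compact varieties, and let $A'|_{B'\cap B''}\hra A''|_{B'\cap B''}$ be an open immersion over $B$. Then the space $A'\cup A''$ obtained by gluing is smooth, separated, and quasi-compact.
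\end{lem}

\begin{proof}
We only need to check that $A'\cap A''\ra A'\times A''$ is a closed immersion. It is the graph of the given open immersion, so it is closed in $A'\times_BA''$. The latter is closed in $A'\times A''$.
\end{proof}

The following example of an analytic torus is classical.

\begin{lem}\label{lem:torus}
There is a smooth, proper, geometrically connected surface $M$ over $\Q_p$, with a rational point, such that for every smooth variety $T$ over any $K$, each divisor of $T\times M$ is the preimage of a divisor of $T$.
\end{lem}

\begin{proof}
Take distinct primes $l_1,\dots,l_4\neq p$ and set $q_1=(pl_1,l_2)$, $q_2=(l_3,pl_4)$, and $M=\bG_m^2/q_1^{\Z}q_2^{\Z}$. On the analytic $\bG_m^2$, line bundles are trivial and units are constant multiples of characters \cite[\S 6.3]{FvdP}. Hence a divisor of $M_K$ is the zero set of a nonzero Laurent series $\vartheta$ with $\vartheta(q_iz)=c_i\chi_i(z)\vartheta(z)$ for some constants $c_i$ and characters $\chi_i$. Computing $\vartheta(q_1q_2z)$ in two ways gives $\chi_1(q_2)=\chi_2(q_1)$. The four coordinates of $q_1,q_2$ are multiplicatively independent, so $\chi_1=\chi_2=1$. For the same reason, $\vartheta(q_1z)=c_1\vartheta(z)$ forces $\vartheta$ to be a monomial. Thus $M_K$ has no nonempty divisor.

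A divisor of $T\times M$ is locally principal. Hence it contains every fiber over a classical point of $T$ that it meets.
\end{proof}

\begin{defn}
Let $\bL$ be a $\Z_p$-local system on a smooth variety $V$ over $\Q_p$. A \emph{relation} on $(V,\bL)$ consists of an affinoid $Z$, \'etale morphisms $f,g\colon Z\ra V$, and an isomorphism $f^\ast\bL\cong g^\ast\bL$. A cover $Y$ of $V_K$ is \emph{invariant} if $f^\ast Y\cong g^\ast Y$ after enlarging $K$. A divisor $\Delta$ of $V_K$ is \emph{invariant} if $f^{-1}\Delta=g^{-1}\Delta$.
\end{defn}

The affinoid $Z$ may be disconnected, so finitely many relations can be combined into one.

\begin{prop}\label{prop:mapping torus}
Let $V$ be a smooth, separated, quasi-compact, geometrically connected variety over $\Q_p$ with a $\Z_p$-local system $\bL$ and a relation $(Z,f,g)$. There exists a variety $X$ with the same four properties and with an open subset $V\times U$, where $U$ is smooth and has a rational point $u$, such that the following hold:
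\begin{enumerate}
\item the pullback of $\bL$ to $V\times U$ extends to a $\Z_p$-local system on $X$;
\item the restriction to $V\times u$ of every cover of $X_K$ is invariant;
\item if $V_K$ has no nonempty invariant divisor, then $X_K$ has no nonempty divisor.
\end{enumerate}
\end{prop}

\begin{proof}
We first replace $f$ and $g$ by open immersions. Choose a closed immersion $\iota\colon Z\hra\bB^m\subset\bP^m$ with $m\geq 1$, and set $V'=V\times\bP^m$ and $Z_1=Z\times\bB^m$. Define \'etale morphisms $f_1,g_1\colon Z_1\ra V'$ by
\[
f_1(z,w)=(f(z),\iota(z)+p^nw),\qquad g_1(z,w)=(g(z),\iota(z)+p^nw).
\]
The complement of the diagonal in $Z\times_{f,V,f}Z$ is a closed subspace of $Z\times Z$, hence an affinoid. The coordinates of $\iota(z)-\iota(z')$ have no common zero on it, so the maximum of their absolute values has a positive lower bound there. For large $n$, therefore, $f_1$ is an \'etale monomorphism, that is, an open immersion. The same holds for $g_1$. Next, let $\sigma_2,\dots,\sigma_r$ generate $\SL_{m+1}(\Z)$, and set $Z_i=V'$, $f_i=\id$, and $g_i=\id\times\sigma_i$ for $2\leq i\leq r$.

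Let $M$ be as in Lemma~\ref{lem:torus}. Choose disjoint open subsets $D_0,\dots,D_r\subset M$ isomorphic to $\bB^2$, with rational points $a_i\in D_i$. In $M\times M$, consider
\[
U'=(D_0\times M)\cup(M\times D_0)\cup(D_1\times M),\qquad U_i=M\times D_i\quad(1\leq i\leq r).
\]
The $U_i$ are disjoint, and $U_i\cap U'=(D_0\times D_i)\sqcup(D_1\times D_i)$. Glue $Z_i\times U_i$ to $V'\times U'$ by $f_i$ over $D_0\times D_i$ and by $g_i$ over $D_1\times D_i$. The resulting variety $X$ is geometrically connected, and it has the other three properties by Lemma~\ref{lem:gluing}. Set $U=\bP^m\times U'$ and $u=(0,a_0,a_0)$. The isomorphisms $f_i^\ast\bL\cong g_i^\ast\bL$ give (1).

Let $Y$ be a cover of $X_K$ and write $Y_{ij}$ for its restriction to $V'\times(a_i,a_j)$, where $i,j\in\{0,1\}$. After enlarging $K$, Lemma~\ref{lem:proper}(3) gives
\[
Y_{01}\cong Y_{00}\cong Y_{10}\cong Y_{11}\quad\text{and}\quad f_1^\ast Y_{01}\cong g_1^\ast Y_{11}.
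\]
By Lemma~\ref{lem:proper}(1), $Y_{00}$ comes from $V$. Restricting to $Z\times0$, we obtain (2).

Let $\Delta$ be a divisor of $X_K$. Lemma~\ref{lem:torus}, applied to the three pieces of $U'$, shows that $\Delta$ meets $V'\times U'$ in $\Delta'\times U'$ for a divisor $\Delta'$ of $V'_K$. Applied to $U_i$, it shows that $\Delta$ meets $Z_i\times U_i$ in $f_i^{-1}\Delta'\times U_i=g_i^{-1}\Delta'\times U_i$. Every orbit of $\SL_{m+1}(\Z)$ in $\bP^m$ is Zariski dense. Hence the equalities for $i\geq2$ show that $\Delta'$ comes from a divisor of $V_K$, and the equality for $i=1$ says that this divisor is invariant. This proves (3).
\end{proof}

\section{A loop with pro-$p$ monodromy}\label{section:loop}

\subsection{Statement}

A \emph{loop} is a union $C=C_1\cup C_2$ of two projective lines that meet in two rational points. For a cover of $C$, each $C_i$ identifies the geometric fibers at these two points. The two identifications differ by a permutation, the \emph{monodromy around $C$}, which is well defined up to conjugation and inversion. A $\Z_p$-torsor means a compatible system of \'etale $\Z/p^n$-torsors.

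\begin{thm}\label{thm:loop}
There exist a morphism $\fkB_0\ra\fkB$ of flat formal schemes of finite type over $\Z_p$, whose generic fiber is an open immersion $B_0\subset B$ of smooth, separated, geometrically connected varieties, a loop $C\subset B_0$, and a $\Z_p$-torsor $\calT$ on $\fkB$ such that the following hold:
\begin{enumerate}
\item over $\fkB_0$, the torsor $\calT$ is induced by a Zariski $\Z$-torsor $\calT_0$ that is trivial on each component of $C$ and has monodromy $\pm1$ around $C$;
\item for every $K$, every cover of $B_K$ has monodromy of $p$-power order around $C$.
\end{enumerate}
\end{thm}

\subsection{Covers of the bidisk and Drinfeld's lemma}

Over any base, let $\Phi$ denote the endomorphism
\[
\Phi(s_1,s_2)=(s_1^p,s_2^{p^2})
\]
of the affine plane or of the bidisk. It is linear over the base.

\begin{prop}\label{prop:bidisk}
Let $Y$ be a cover of $\bB^2_K$ such that $\Phi^\ast Y\cong Y$. Assume that $Y$ is split on the diagonal after enlarging $K$. Then the geometric monodromy group of $Y$ is an abelian $p$-group.
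\end{prop}

\begin{proof}
Let $R'$ be the integral closure of $R=\calO_K\langle s_1,s_2\rangle$ in $\calO(Y)$; it is finite over $R$. Enlarge $K$ so that $Y$ is split on the diagonal and so that $R'/\varpi$ is reduced, where $\varpi$ is a uniformizer. The latter is possible by the reduced fiber theorem \cite{BLR}.

We claim that $R'$ is \'etale over $R$. The algebra $R'_{(\varpi)}$ is the maximal order of an \'etale algebra over the fraction field of the discrete valuation ring $R_{(\varpi)}$. By hypothesis, $\Phi^\ast R'_{(\varpi)}$ is an order in an isomorphic algebra. Since $\Phi$ preserves the valuation, the two discriminants have the same valuation. Therefore $\Phi^\ast R'_{(\varpi)}\cong R'_{(\varpi)}$.

It follows that the finite algebra $R'_{(\varpi)}/\varpi$ over $\kappa=k(s_1,s_2)$ stays reduced after base change along $\Phi^\ast\colon\kappa\ra\kappa$. The image of this map lies in $\kappa^p$, so this field extension contains $\kappa^{1/p}$. Hence $R'_{(\varpi)}/\varpi$ is separable over $\kappa$. Thus $R'$ is \'etale over $R$ in codimension one, and the claim follows from Zariski--Nagata purity.

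We obtain a cover $\overline{Y}=\Spec R'/\varpi$ of $\A^2_k$ with the same monodromy group $Q$ as $Y$. By normality, it is split on the diagonal and satisfies $\Phi^\ast\overline{Y}\cong\overline{Y}$. These data are defined over a finitely generated subring of $k$, and the $Q$-torsor attached to $\overline{Y}$ remains geometrically connected over a dense open subset of the spectrum of this subring. After specializing, we may thus assume $k=\F_q$ with $q=p^d$.

Now $\Phi^d$ is the composite of the absolute $q$-Frobenius and the partial Frobenius $(s_1,s_2)\mapsto(s_1,s_2^q)$. Hence $\overline{Y}$ is isomorphic to its pullback under the partial Frobenius. Drinfeld's lemma (\cite[Theorem 2.1]{Drinfeld}, \cite[IV.2]{Lafforgue}) says that such a cover is split by a product of covers of the two factors. So, writing $G=\pi_1(\A^1_{\overline{k}},0)$, the geometric monodromy of $\overline{Y}$ is given by a surjection $\rho\colon G\times G\ra Q$. Since $\overline{Y}$ is split on the diagonal, we have $\rho(g,1)=\rho(1,g)^{-1}$ for all $g\in G$. The commuting subgroups $\rho(G\times1)$ and $\rho(1\times G)$ are therefore both equal to $Q$. Thus $Q$ is an abelian quotient of $G$. As $G$ has no nontrivial quotient of order prime to $p$, it is a $p$-group.
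\end{proof}

\subsection{Proof of Theorem~\ref{thm:loop}}

We work over $\Z_p$. Let $P=\bP^3$ have coordinates $[s_0:s_1:s_2:s_3]$ and let $H$ be the line $s_0=s_3=0$. In $P\smallsetminus H$, consider the closed subschemes
\[
\A^2=\{s_3=0\}\quad\text{and}\quad\Pi=\{s_1=s_2\},
\]
where we normalize $s_0=1$ on the first. They meet along the diagonal of $\A^2$. The points $o=(0,0)$ and $b=(1,0)$ of $\A^2$ are fixed by $\Phi$. In $\bP^2$, let $C_1$ be the line $z_0=0$ and $C_2$ the conic $z_0^2=z_1z_2$, and let $v_1,v_2$ be their two common points. Write $\Gamma_{\id},\Gamma_\Phi\subset\A^2\times\A^2$ for the graphs of $\id$ and $\Phi$. We consider five subschemes of $P\times P\times\bP^2$:
\begin{gather*}
Z_1=(\A^2\cup\Pi)\times P\times v_1,\qquad Z_2=P\times\A^2\times v_2,\\
Z_3=\Gamma_{\id}\times C_1,\qquad Z_4=\Gamma_\Phi\times C_2,\qquad Z_5=o\times o\times\bP^2.
\end{gather*}
Since $\Phi$ is finite, the boundary of either graph lies in $H\times H$. Hence all $Z_i$ are closed subschemes of the complement $\Omega$ of
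\[
(H\times P\times v_1)\cup(P\times H\times v_2)\cup(H\times H\times\bP^2).
\]
Let $\overline{Z}$ be the reduced union of their special fibers $\overline{Z}_i$.

\begin{construction}[The torsor]
Let $F$ denote the Frobenius of Witt vectors. The Artin--Schreier--Witt equation
\[
F\eta-\eta=[s_1]-[s_2]-1
\]
defines a $\Z_p$-torsor $T$ on $\A^2_{\F_p}$. We extend it over $\Pi_{\F_p}$ by the equation $F\eta-\eta=-1$. The formula
\[
\alpha(\eta)=\eta+[s_1]-[s_2]-[s_2^p]
\]
defines an isomorphism $\alpha\colon T\cong\Phi^\ast T$ on $\A^2_{\F_p}$. It is the identity at $o$. At $b$, the torsor $T$ is trivial and $\alpha$ is translation by $1$.

Covers can be glued along the intersection of two closed subschemes \cite[Expos\'e IX, \S 4]{SGA1}, and we do so in three steps. Start with $\pr_1^\ast T$ on $\overline{Z}_1$ and $\pr_2^\ast T$ on $\overline{Z}_2$. First glue in $\pr_1^\ast T$ on $\overline{Z}_3$, using the identity over both $v_1$ and $v_2$. The scheme $\overline{Z}_4$ meets the previous pieces exactly in $\Gamma_\Phi\times\{v_1,v_2\}\subset\overline{Z}_1\sqcup\overline{Z}_2$. Glue in $\pr_1^\ast T$ on $\overline{Z}_4$, using the identity over $v_1$ and $\alpha$ over $v_2$. Finally, $\overline{Z}_5$ meets the previous pieces in $o\times o\times(C_1\cup C_2)$. Since $\alpha$ is the identity at $o$, our torsor comes from $\Spec\F_p$ there, and so it extends over $\overline{Z}_5$.

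We obtain a $\Z_p$-torsor on $\overline{Z}$. Its restriction to the loop $\overline{C}=b\times b\times(C_1\cup C_2)_{\F_p}$ is induced by the Zariski $\Z$-torsor that is trivial on both components and is glued by $0$ at $v_1$ and by $1$ at $v_2$.
\end{construction}

\begin{construction}[The tubes]
Let $I\subset\calO_\Omega$ be the ideal of $\overline{Z}$ and let $\fkB$ be the $p$-adic completion of the dilatation $\Spec_\Omega\calO_\Omega[I/p]$. Its generic fiber $B$ is the closed tube of radius $\lvert p\rvert$ around $\overline{Z}$, which is a quasi-compact open subset of $P\times P\times\bP^2$. The special fiber of $\fkB$ maps to $\overline{Z}$, so the above torsor pulls back and lifts uniquely to a torsor $\calT$ on $\fkB$. If a smooth $\Z_p$-scheme maps to some $Z_i$, then its $p$-adic completion maps to $\fkB$.

Define $\fkB_0\ra\fkB$ in the same way from $\overline{C}\subset\overline{Z}$. Its generic fiber $B_0$ is open in $B$ and contains the loop $C=b\times b\times(C_1\cup C_2)_{\Q_p}$. Property (1) holds by construction.
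\end{construction}

We verify (2). Let $Y$ be a cover of $B_K$; we use Lemma~\ref{lem:proper}(1) repeatedly. The restrictions of $Y$ to $\bB^2\times P\times v_1$ and $P\times\bB^2\times v_2$ come from covers $Y_1$ and $Y_2$ of $\bB^2$. The pieces $Z_3$ and $Z_4$ give isomorphisms $Y_1\cong Y_2$ and $Y_1\cong\Phi^\ast Y_2$, and hence an isomorphism
\[
\beta\colon Y_1\cong\Phi^\ast Y_1.
\]
For $z\in\{o,b\}$, the permutation $\beta_z$ of the geometric fiber of $Y_1$ at $z$ is the monodromy of $Y$ around $z\times z\times(C_1\cup C_2)$. The piece $Z_5$ shows $\beta_o=\id$.

The morphism
\[
\A^1\times\bP^1\ra\Pi,\qquad(s,[a:c])\mapsto[a:as:as:c]
\]
is the diagonal of $\A^2$ at $[1:0]$ and is constant at $[0:1]$. Pulling $Y$ back along it, via $\Pi\times o\times v_1\subset Z_1$, we see that $Y_1$ is constant on the diagonal. By Proposition~\ref{prop:bidisk}, the monodromy group of $Y_1$ is a $p$-group after enlarging $K$.

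Choose an \'etale path $\delta$ from $o$ to $b$ in $\bB^2_K$. By naturality, $\beta_b\circ\delta=\Phi_\ast\delta\circ\beta_o$ on the geometric fibers of $Y_1$. Therefore $\beta_b=\Phi_\ast\delta\circ\delta^{-1}$ belongs to the monodromy group of $Y_1$ at $b$, and its order is a power of $p$.

It remains to achieve connectedness. Replace $B$ and $B_0$ by their connected components containing $C$, and the formal schemes by the flat closures of these components. This affects neither (1) nor (2), and the proof of Theorem~\ref{thm:loop} is complete.

\section{Hecke invariant covers of a modular curve}\label{section:Hecke}

\subsection{Statement}

Set $N=p^2$ and fix a prime $\ell\equiv1\bmod N$. Let $S$ be the modular curve over $\Q_p$ classifying elliptic curves $E$ with an embedding $i\colon\mu_N\hra E$. It is a fine moduli space because $N\geq4$, and it is geometrically connected. Let $S'$ classify such pairs together with an isogeny $\phi\colon E\ra E'$ of degree $\ell$. The maps $d_1,d_2\colon S'\ra S$ given by $(E,i)$ and $(E',\phi\circ i)$ are finite \'etale. Define affinoids
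\[
S_0=\{\lvert j\rvert\leq\lvert p\rvert^{-1}\}\subset S,\qquad S_0'=d_1^{-1}S_0\cap d_2^{-1}S_0.
\]
The affinoid $S_0$ is geometrically connected, being the complement of disjoint open disks in the compactification of $S$. The Tate curve $\bG_m/q^{\Z}$ with its standard $\mu_N$ embeds the circle $\{\lvert q\rvert=\lvert p\rvert\}$ as an open subset of $S_0$. We call it the \emph{circle at $\infty$}.

A cover of an annulus or punctured disk with coordinate $q$ is \emph{Kummer} if, after enlarging $K$, it is split by adjoining $q^{1/n}$ for some $n$. Equivalently, it becomes a disjoint union of covers given by $q^{1/n_i}$. Kummer covers, and the morphisms between them, extend uniquely from an annulus to the punctured disk.

\begin{thm}\label{thm:Hecke}
Let $Y$ be a cover of $S_{0,K}$ such that $d_1^\ast Y\cong d_2^\ast Y$ over $S_0'$.
\begin{enumerate}
\item The restriction of $Y$ to the circle at $\infty$ is Kummer.
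\item If the geometric monodromy group of this restriction is a $p$-group, then so is that of $Y$.
\end{enumerate}
\end{thm}

\subsection{Preliminaries on the bounded Robba ring}

Let $\calR$ be the union, over $r<1$, of the rings of bounded analytic functions on the annuli $r\leq\lvert t\rvert<1$ over $K$. It is a henselian discretely valued field with residue field $\kappa=k((t))$, and a uniformizer $\varpi$ of $K$ is a uniformizer of $\calR$ \cite[\S 15.1]{Kedlaya}. Let $\psi$ denote the $K$-linear substitution $t\mapsto t^\ell$.

\begin{lem}\label{lem:Robba}
Let $\calA$ be a finite \'etale $\calR$-algebra with $\psi^\ast\calA\cong\calA$. After enlarging $K$, it is split by $\calR[t^{1/n}]$ for some $n$.
\end{lem}

\begin{proof}
Each $\calR\otimes_KK'[t^{1/n}]$ with $K'/K$ finite is again a bounded Robba ring. Let $\calR_\infty$ be their union; $\psi$ extends to an automorphism of it. The field $\calR_\infty$ is henselian, its value group is divisible, and its residue field contains the maximal tame extension of $k((t))$. So its absolute Galois group is pro-$p$. If $\calA$ were not split over $\calR_\infty$, the subextensions of degree $p$ of its splitting field would give a nontrivial finite $\psi$-stable subgroup of $\calR_\infty^\times/(\calR_\infty^\times)^p$.

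After renaming $K$ and $t$, it is thus enough to prove the following. Assume $\mu_p\subset K$, let $d>1$ be a power of $\ell$, and let $u\in\calR^\times$ have a class modulo $p$-th powers that is fixed by $t\mapsto t^d$. Then $u\in K^\times t^{\Z}(\calR^\times)^p$.

Note first that, replacing $d$ by a power, we may assume $d\equiv 1\bmod p$. The classes in $K^\times t^{\Z}$ are then fixed, so we may divide by them. We may therefore assume that $u$ is a unit with reduction $\overline{u}\in1+tk[[t]]$. The form $d\log\overline{u}\in k[[t]]\,dt$ is fixed by $t\mapsto t^d$, so it vanishes and $\overline{u}$ is a $p$-th power. Hence we may assume $u\equiv1\bmod\varpi$.

Let $e$ be the valuation of $p$ and $e'=pe/(p-1)$. Filter $\calR^\times/(\calR^\times)^p$ by the images of the units congruent to $1$ modulo $\varpi^i$. This filtration vanishes for $i>e'$. For $i\geq1$, the leading coefficient identifies its $i$-th graded piece with
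\[
\kappa\ \ (i<e',\ p\nmid i),\qquad\kappa/\kappa^p\ \ (i<e',\ p\mid i),\qquad\kappa/\{a^p-a\}\ \ (i=e');
\]
see \cite{Bloch-Kato}. In the last case we use $(\zeta_p-1)^p$ in place of $\varpi^{e'}$. Modulo constants, each class has a unique representative that is, respectively, a Laurent series without constant term, a Laurent series with exponents prime to $p$, or a polynomial in $t^{-1}$ with exponents prime to $p$. The substitution $t\mapsto t^d$ preserves these sets of representatives and fixes only $0$. Thus a fixed class in a graded piece comes from $K^\times$, and we conclude by induction on $i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Hecke}}

We enlarge $K$ freely, and we choose a primitive $N$-th root of unity $\zeta\in K$. The locus $\lvert j\rvert>1$ of the $j$-line is the punctured open unit disk with coordinate $q$. Its preimage in $S$ is a Kummer cover, whose components are the images of the maps
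\[
\nu\colon t\longmapsto\bigl(\bG_m/t^{N\Z},\ i(\zeta)=\zeta^at^b\bigr)\qquad(0<\lvert t\rvert<1),
\]
where $(a,b)$ has order $N$ in $(\Z/N)^2$.

We first show that $Y$ is Kummer near every cusp. The map $\nu$ sends the annulus $J=\{\lvert p\rvert^{1/N}\leq\lvert t\rvert<1\}$ into $S_0$. Since $\ell\equiv1\bmod N$, the isogeny $z\mapsto z^\ell$ defines a map $\psi^{-1}J\ra S_0'$ whose composites with $d_1$ and $d_2$ are $\nu$ and $\nu\circ\psi$. Hence
\begin{equation}\label{eq:self-similar}
\nu^\ast Y|_{\psi^{-1}J}\cong\psi^\ast\nu^\ast Y.
\end{equation}
As $S_0$ and $S_0'$ are affinoid, the cover $\nu^\ast Y$ and this isomorphism are defined over rings of bounded functions. By Lemma~\ref{lem:Robba}, $\nu^\ast Y$ is Kummer on some annulus $r\leq\lvert t\rvert<1$. This annulus contains $\psi^{-n}J$ for large $n$. Iterating \eqref{eq:self-similar}, we find that the pullback of $\nu^\ast Y$ along $\psi^n\colon\psi^{-n}J\ra J$ is Kummer. Thus $\nu^\ast Y$ is Kummer on all of $J$. In particular, (1) holds.

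Consequently, $Y$ extends to a cover of $S_K$ that is Kummer over $\lvert j\rvert>1$. It extends further to a finite morphism onto the compactified curve, so it is algebraic by GAGA. The Tate parameters $q,q'$ of $\ell$-isogenous curves satisfy $q'=q^\ell$ or $q=q'^\ell$. Hence the cover $\Isom(d_1^\ast Y,d_2^\ast Y)$ of $S'$ is Kummer on each of the punctured disks that make up the locus $\lvert j\rvert>1$ of $S'$. Each of these disks meets $S_0'$ in a nonempty annulus, so the given section over $S_0'$ extends to $S'$. Its image is a connected component and is therefore algebraic.

We now pass to $\overline{K}$. In characteristic zero, the fundamental group does not depend on the algebraically closed base field. So $Y$ corresponds to an action of $\Gamma=\Gamma_1(N)$ on a finite set. Put $g=\operatorname{diag}(\ell,1)$. The curve $S'$ corresponds to $\Gamma'=\Gamma\cap g^{-1}\Gamma g$, and $d_2$ corresponds to conjugation by $g$. The isomorphism $d_1^\ast Y\cong d_2^\ast Y$ therefore extends the action of $\Gamma$ to the amalgam $\Gamma\ast_{\Gamma'}g^{-1}\Gamma g$. This amalgam is
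\[
\widetilde{\Gamma}=\Bigl\{\gamma\in\SL_2(\Z[1/\ell])\Bigm|\gamma\equiv\begin{pmatrix}1&\ast\\0&1\end{pmatrix}\bmod N\Bigr\}.
\]
Indeed, $\widetilde{\Gamma}$ is dense in $\SL_2(\Q_\ell)$, and $\Gamma$ and $g^{-1}\Gamma g$ are its stabilizers of two adjacent vertices of the tree; so \cite[II.1.4]{Serre-trees} applies.

By \cite{Mennicke,Serre-CSP}, every subgroup of finite index in $\SL_2(\Z[1/\ell])$ contains a principal congruence subgroup. Hence $\Gamma$ acts through its image in $\SL_2(\Z/p^an)$ for some $a\geq2$ and some $n$ prime to $p$. This image is the product of a $p$-group and $\SL_2(\Z/n)$. The hypothesis of (2) says that the ramification indices above the cusp $\infty$ are powers of $p$, that is, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts with $p$-power order. Its component in $\SL_2(\Z/n)$ is a power of it and has order $n$, so this component acts trivially. Since its conjugates generate $\SL_2(\Z/n)$, we obtain (2).

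\subsection{Elliptic curves with additive reduction}

Let $F$ be a finite extension of $K$ with normalized valuation $v_F$. For an elliptic curve $E$ over $F$, the integer $v_F(\disc E)$ is well defined modulo $12$.

\begin{defn}
We say that $E$ is \emph{tamely additive} if $\lvert j(E)\rvert\leq1$ and $v_F(\disc E)$ is not divisible by $4$ when $p$ is odd, and not divisible by $3$ when $p=2$.
\end{defn}

This condition is open on $S(F)$. It is preserved by extensions of $F$ whose ramification index is a power of $p$.

\begin{lem}\label{lem:not semistable}
If $E$ is tamely additive, then $V_pE$ is not semistable.
\end{lem}

\begin{proof}
This is well known (cf.~\cite{Coleman-Iovita}). The curve $E$ acquires good reduction over a finite Galois extension, and the inertia group acts on the special fiber by automorphisms. This induces its action on $D_{\mathrm{pst}}(V_pE)$, which is the rational Dieudonn\'e module of the special fiber. Automorphisms act faithfully on the latter. If $V_pE$ were semistable, inertia would therefore act trivially on the special fiber. Then $E$ would have good reduction \cite[\S 2]{Serre-Tate}, and $12$ would divide $v_F(\disc E)$.
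\end{proof}

The next lemma is in the spirit of \cite{Lawrence-Li}.

\begin{lem}\label{lem:additive}
For every $K$, there exist a finite extension $F$ of $K$ and a point $(E,i)\in S_0(F)$ with $E$ tamely additive.
\end{lem}

\begin{proof}
It suffices to find a tamely additive $E$ such that inertia acts on $E[p]$ through a $p$-group. Indeed, $F(E[N])/F$ then has $p$-power ramification index, and $i$ exists over $F(E[N])$. Let $\varpi$ be a uniformizer of $F$, let $e=v_F(p)$, and let $E_\lambda$ be the Legendre curve $Y^2=X(X-1)(X-\lambda)$.

If $p=2$, choose $F$ with $3\mid e$ and take $E=E_\varpi$. The group $E[2]$ is rational, $v_F(j)=8e-2>0$, and $v_F(\disc E)=4e+2$.

Let $p$ be odd and $h=(p-1)/2$. Choose $F$ containing $\mu_p$ and $W(\F_{p^2})$; then $p-1$ divides $e$. The Hasse polynomial of the Legendre family has simple roots modulo $p$, which lie in $\F_{p^2}\smallsetminus\{0,1\}$ \cite[V.4]{Silverman}. Lift one of them to a root $\lambda_0\in\calO_F$ and set $\lambda=\lambda_0+\varpi^h$. Then $E_\lambda$ has good reduction, and its Hasse invariant has valuation $h<ep/(p+1)$. So $E_\lambda$ has a canonical subgroup, and the formal parameter $z$ of a generator has valuation $(e-h)/(p-1)\in\frac12+\Z$ \cite[Chapter 3]{Katz}.

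Inertia acts on this subgroup by the reduction of $\sigma\mapsto\sigma(z)/z$, which is the quadratic character $\chi$ of $F(\sqrt{\varpi})$. Since $\mu_p\subset F$, it also acts by $\chi$ on the quotient of $E_\lambda[p]$. Let $E$ be the twist of $E_\lambda$ by $\chi$. Then inertia acts unipotently on $E[p]$, and $v_F(\disc E)\equiv6\bmod12$.
\end{proof}

\section{Construction of the local system}\label{section:construction}

In this section, we glue the universal elliptic curve to two bundles over the spaces of Theorem~\ref{thm:loop}. We then obtain $X$ from Proposition~\ref{prop:mapping torus}.

\subsection{Kummer extensions}\label{subsection:Kummer}

We work on the \'etale site of a variety. Let $\Lambda$ be a locally constant sheaf of finite free $\Z$-modules and $h\colon\Lambda\ra\calO^\times$ a homomorphism. The sheaves
\[
\calK(h)/p^n=\{(m,z)\in\Lambda\times\calO^\times\mid z^{p^n}=h(m)\}\big/\{(p^nm,h(m))\}
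\]
with transition maps $(m,z)\mapsto(m,z^p)$ form a $\Z_p$-local system $\calK(h)$. It is an extension of $\Lambda\otimes\Z_p$ by $\Z_p(1)$. The construction is functorial in $(\Lambda,h)$, and $\calK(hh')$ is the Baer sum of $\calK(h)$ and $\calK(h')$.

When $h$ is close to $1$, the lattice $\Lambda$ is not needed. The sheaf
\[
\calN_n=\{(a,z)\in\calO^+\times\calO^\times\mid z^{p^n}=\exp(p^2a)\}\big/\{(p^na,\exp(p^2a))\}
\]
is killed by $p^n$ and is an extension of $\calO^+/p^n$ by $\mu_{p^n}$, with the same transition maps. Let $\Lambda_p$ be a $\Z_p$-local system and $\lambda$ a compatible system of homomorphisms $\Lambda_p/p^n\ra\calO^+/p^n$. Pulling back the $\calN_n$ gives an extension $\calN(\lambda)$ of $\Lambda_p$ by $\Z_p(1)$. If $\lambda$ comes from a homomorphism $\Lambda\ra\calO^+$, then $(m,z)\mapsto(\lambda(m),z)$ induces an isomorphism
\begin{equation}\label{eq:Kummer}
\calK(\exp(p^2\lambda))\cong\calN(\lambda).
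\end{equation}

\subsection{The variety $V$}

We use the notation of Theorem~\ref{thm:loop}.

\begin{construction}[The elliptic piece]
Let $\calE\ra S_0$ be the universal elliptic curve. For a point $P$ of an elliptic curve $E$, the groups
\[
\{(m,Q)\in\Z\times E\mid p^nQ=mP\}\big/\{(p^nm,mP)\}
\]
define an extension of $\Z_p$ by $T_pE$, namely the Tate module of the $1$-motive $[\Z\ra E]$. This gives a $\Z_p$-local system $\bL$ of rank three on $\calE$. Isogenies of degree prime to $p$ induce isomorphisms on it.

Set
\[
W=\{(x,y)\in\bG_m^2\mid\lvert x\rvert=\lvert p\rvert,\ \lvert y\rvert=1\}.
\]
Sending $(x,y)$ to the point $y$ of $\bG_m/x^{\Z}$ identifies $W$ with an open subset of $\calE$ above the circle at $\infty$. We have $\bL|_W\cong\calK(h)$, where $h\colon\Z e_1\oplus\Z e_2\ra\calO^\times$ is given by $h(e_1)=x$ and $h(e_2)=y$. The isomorphism sends $(m_1e_1+m_2e_2,z)$ to $(m_2,z\bmod x^{\Z})$.
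\end{construction}

\begin{construction}[The twisted pieces]
Let $a\in\Z_p$ act on $\Z_pe_1\oplus\Z_pe_2$ by $e_1\mapsto e_1+ae_2$ and $e_2\mapsto e_2$. Twisting by $\calT$ gives a $\Z_p$-local system $\Lambda_p$ on $\fkB$. It has a global section $e_2$ and a linear form $\epsilon$ with $\epsilon(e_1)=1$ and $\epsilon(e_2)=0$. Over $\fkB_0$, the torsor $\calT_0$ gives a Zariski locally constant lattice $\Lambda$ with $\Lambda\otimes\Z_p=\Lambda_p$.

By \'etale descent, the sheaves $\Lambda_p^\vee\otimes\calO_{\fkB}/p^n$ form a vector bundle on $\fkB$. Let $\fkA$ be its formal total space and $A\ra B$ the generic fiber, a bundle of closed bidisks. It carries a tautological system $\lambda$ of maps $\Lambda_p/p^n\ra\calO^+/p^n$. We define $\bL$ on $A$ as the Baer sum of $\calN(\lambda)$ and $\epsilon^\ast\calK(p)$. Here $\calK(p)$ is attached to $\Z\ra\calO^\times$, $1\mapsto p$.

Let $A_0\ra B_0$ classify homomorphisms $h\colon\Lambda\ra\calO^\times$ with $\lvert h(m)\rvert=\lvert p\rvert^{\epsilon(m)}$. It is a locally trivial bundle with fiber $W$, and we set $\bL=\calK(h)$ on it. The formula
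\[
h=p^{\epsilon}\exp(p^2\lambda)
\]
defines an open immersion $A|_{B_0}\hra A_0$. By \eqref{eq:Kummer}, it identifies the two local systems.
\end{construction}

Let $c$ be a node of $C$. Choose an open neighborhood $D\subset B_0$ of $c$ that is isomorphic to a closed unit polydisk, together with a trivialization of $\calT_0$ on $D$. Then $A_0|_D=W\times D$ is open in $\calE\times D$, compatibly with $\bL$. Two applications of Lemma~\ref{lem:gluing} show that
\[
V=A\cup A_0\cup(\calE\times D)
\]
is a smooth, separated, quasi-compact variety over $\Q_p$. It is geometrically connected, and it carries a $\Z_p$-local system $\bL$ of rank three.

The function $y$ extends to $A\cup A_0$, as $\exp(p^2\lambda(e_2))$ on $A$ and as $h(e_2)$ on $A_0$. The automorphism $m\mapsto m+\epsilon(m)e_2$ of $\Lambda_p$ and $\Lambda$ induces an automorphism $\gamma$ of $A\cup A_0$ over $B$ that preserves $\bL$. On $W$, it is $\gamma(x,y)=(xy,y)$.

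\subsection{The relation}

We equip $(V,\bL)$ with the disjoint union of the following finitely many relations. Only the first is needed for finite \'etale covers; the others serve to remove divisors. In (R2)--(R4), the map $f$ is the inclusion.

\begin{itemize}
\item[(R1)] Let $Z$ be an affinoid neighborhood of the zero section in $d_1^\ast\calE$ over $S_0'$. It exists because the complement of the nonzero $2$-torsion is relatively affine. The projection and the universal isogeny give two \'etale maps $Z\times D\ra\calE\times D$.
\item[(R2)] Cover $\calE$ by finitely many affinoids $Z$. On each $Z\times D$, take $g=[\ell]\times\id$. Also take for $g$ the translations of $D$ by the standard basis vectors.
\item[(R3)] Cover $\fkB$ by finitely many affine opens $\fkU$. Cover $\fkB_0$ likewise by affine opens $\fkU$ on which $\calT_0$ is trivial. On the affinoid part of $A$, respectively $A_0$, above each $\fkU$, take $g=\gamma$.
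\item[(R4)] For each $\fkU$ in (R3), choose finitely many derivations $\xi$ of $\calO(\fkU)$ that span the tangent bundle of the generic fiber. On the same affinoids, take $g=\theta_\xi$, defined below.
\end{itemize}

The automorphism $\exp(p^2\xi)$ of $\fkU$ is the identity modulo $p^2$. In the case of $A_0$, the bundle is trivial over $\fkU$, and we let $\theta_\xi=\id_W\times\exp(p^2\xi)$. In the case of $A$, the automorphism $\exp(p^2\xi)$ has a unique lift to $\calT$ that is the identity modulo $p^2$. This lift induces an automorphism $\theta_\xi$ of $\fkA|_{\fkU}$ preserving $(\Lambda_p,e_2,\epsilon,\lambda)$.

In both cases, $\theta_\xi$ preserves $\bL$ and $y$, and it is the identity modulo $p^2$ on an affine formal model. Hence $\log\theta_\xi$ converges to a vector field that lifts $p^2\xi$ and kills $y$.

\begin{lem}\label{lem:no divisors}
For every $K$, the variety $V_K$ has no nonempty invariant divisor.
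\end{lem}

\begin{proof}
Let $\Delta$ be an invariant divisor. We may enlarge $K$, and we argue with $\overline{K}$-points.

We first show that $\Delta$ does not meet $\calE\times D$. The integral translates of a point of $D$ are Zariski dense. So by (R2), the intersection is $\Delta'\times D$ for a divisor $\Delta'$ of $\calE$ with $[\ell]^{-1}\Delta'=\Delta'$. By counting, a finite subset of an elliptic curve that equals its preimage under $[\ell]$ is empty. Thus $\Delta'$ is the preimage of a finite subset $\Sigma\subset S_0$.

By (R1), the set $\Sigma$ is stable under those $\ell$-isogenies that stay in $S_0$. From a Tate curve with parameter $q$, such isogenies lead to the parameters $q^{1/\ell^n}$, which have distinct absolute values. From a curve with $\lvert j\rvert\leq1$, they lead to all curves isogenous to it by a power of $\ell$, and in characteristic zero there are infinitely many of these. Hence $\Sigma$ is empty.

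Now consider $A\cup A_0$, on which $dy$ vanishes nowhere. Let $z$ be a smooth point of $\Delta$ such that $y(z)$ is not a root of unity. On the affinoids in (R4), the ideal of $\Delta$ is closed and stable under $\theta_\xi$. Hence the vector fields $\log\theta_\xi$ are tangent to $\Delta$ at $z$. Next, fix the value of $y$ and the image in $B$ to be those of $z$. This cuts out a disk in $A$ or a circle in $A_0$, in which the $\gamma$-orbit of $z$ is infinite. By (R3), this curve lies in $\Delta$. Its tangent line and the vectors $\log\theta_\xi$ span $\ker dy$. Therefore $T_z\Delta=\ker dy$.

If $dy|_\Delta$ were nonzero at some smooth point, it would also be nonzero at a nearby smooth point where $y$ is not a root of unity. We have just excluded this. So $y$ is constant on each irreducible component of $\Delta$, after enlarging $K$.

A fiber of $y$ is a circle bundle over $B_0$, possibly glued to a disk bundle over $B$. It is smooth and connected, hence irreducible, and it meets $W\times D$. A nonempty $\Delta$ would contain such a fiber, contrary to the first part of the proof.
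\end{proof}

\begin{defn}\label{def:X}
Let $X\supset V\times U$ be the variety attached to $(V,\bL)$ and the above relation by Proposition~\ref{prop:mapping torus}. We write $\bL$ also for the resulting local system on $X$.
\end{defn}

\section{Failure of the global $p$-adic monodromy theorem}\label{section:main}

\subsection{Statement of the theorem}

Theorem~\ref{thm:intro} is contained in the following statement. We embed $S_0$ into $X$ as the zero section of $\calE\times c\times u$.

\begin{thm}\label{thm:main}
The variety $X$ of Definition~\ref{def:X} is smooth, separated, quasi-compact, and geometrically connected over $\Q_p$, and $\bL$ is a de Rham $\Z_p$-local system of rank three. For every $K$, the following hold:
\begin{enumerate}
\item for every cover of $X_K$, the geometric monodromy group of its restriction to $S_0$ is a $p$-group;
\item for every alteration $X'\ra X_K$, there is a classical point of $X'$ at which $\bL$ is not semistable.
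\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}

The properties of $X$ are part of Proposition~\ref{prop:mapping torus}. At a classical point of $S_0$, the stalk of $\bL$ is $T_pE\oplus\Z_p$, which is de Rham. By \cite[Theorem 3.9]{Liu-Zhu}, a local system on a smooth connected variety is de Rham if it is so at one classical point. Hence $\bL$ is de Rham.

We prove (1). Let $Y$ be a cover of $X_K$, and let $Y_S$ and $Y_W$ be its restrictions to $S_0$ and to $W\times c\times u$. By Proposition~\ref{prop:mapping torus}(2) and (R1), we have $d_1^\ast Y_S\cong d_2^\ast Y_S$ after enlarging $K$. So $Y_S$ is Kummer on the circle at $\infty$, by Theorem~\ref{thm:Hecke}(1).

By Lemma~\ref{lem:proper}(2), the pullback of $Y_W$ along $(x,y)\mapsto(x,y^n)$ comes from this circle for some $n$. After increasing $n$ and enlarging $K$, the cover $Y_W$ is therefore split by adjoining $(x/p)^{1/n}$ and $y^{1/n}$. Take the fixed point $w=(p,1)$ of $\gamma$ as the base point. The monodromy representation of $Y_W$ factors through the corresponding quotient $\mu_n\times\mu_n$ of $\pi_1(W_K,w)$. Let $\rho$ denote the induced representation of $\mu_n\times\mu_n$. The action of $\gamma$ on this quotient is
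\[
\gamma_\ast(\zeta,\zeta')=(\zeta\zeta',\zeta').
\]

By Theorem~\ref{thm:loop}(1), the space $A_0|_C$ consists of two copies of $W\times\bP^1$, glued by the identity over $c$ and by $\gamma^{\pm1}$ over the other node. Lemma~\ref{lem:proper}(1) thus gives an isomorphism
\[
\beta\colon Y_W\cong\gamma^\ast Y_W.
\]
The zero section $B\ra A$ passes through $w$ in every fiber of $A_0$. Hence the permutation induced by $\beta$ on the geometric fiber at $w$ is the monodromy around $C$ of the restriction of $Y$ to $B$. By Theorem~\ref{thm:loop}(2), its order is $p^a$ for some $a$.

The $p^a$-th iterate of $\beta$ is then an isomorphism $Y_W\cong(\gamma^{p^a})^\ast Y_W$ that is the identity at $w$. In other words,
\[
\rho(\zeta\zeta'^{\,p^a},\zeta')=\rho(\zeta,\zeta')\qquad\text{for all }\zeta,\zeta'\in\mu_n.
\]
So $\rho(\mu_n\times1)$ is killed by $p^a$. This group is the geometric monodromy group of $Y_S$ on the circle at $\infty$, which is the locus $y=1$ in $W$. Now (1) follows from Theorem~\ref{thm:Hecke}(2).

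We prove (2). Let $X'\ra X_K$ be an alteration that is finite over a dense Zariski open subset $X^\circ$. The variety $X_K$ is irreducible, so we may replace $X'$ by the normalization of an irreducible component that surjects onto $X_K$ (see \cite{Conrad}). Consider the Stein factorization $X'\ra Y\ra X_K$. The variety $Y$ is normal and irreducible, it is finite and surjective over $X_K$, and $X'\ra Y$ is an isomorphism above $X^\circ$.

By Zariski--Nagata purity, the branch locus of $Y\ra X_K$ is a divisor. It is empty by Lemma~\ref{lem:no divisors} and Proposition~\ref{prop:mapping torus}(3). Thus $Y$ is a cover of $X_K$.

By (1), we can enlarge $K$ so that the monodromy group of $Y|_{S_0}$ is a $p$-group. Lemma~\ref{lem:additive} gives a tamely additive point of $S_0(F)$ for some finite extension $F$ of $K$. It lifts to a point of $Y(F')$, where $[F':F]$ is a power of $p$, and its elliptic curve is still tamely additive over $F'$.

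Consider the set of points of $Y(F')$ that lie above the open subset $\calE\times D\times U$ of $X$ and whose elliptic curve is tamely additive. We have shown that it is nonempty, and it is open in $Y(F')$. Since $Y$ is smooth, such a set is not contained in a nowhere dense Zariski closed subset. Hence it contains a point above $X^\circ$, which lifts to $X'(F')$.

The stalk of $\bL[p^{-1}]$ at this $F'$-valued point has a subrepresentation $V_pE$ with $E$ tamely additive. By Lemma~\ref{lem:not semistable}, the stalk is not semistable over $F'$. It is therefore not semistable over the residue field of the underlying classical point of $X'$. This proves Theorem~\ref{thm:main}.

\end{document}
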